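\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\wt}{\operatorname{wt}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The shape of the Hilbert function of a complete intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every dimension $d>0$, the Hilbert function of a local complete intersection can approximate, after rescaling, any positive continuous function on an interval. The ring can be chosen with an isolated singularity, and so that the associated graded ring of the normal filtration of its maximal ideal is a reduced complete intersection.
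\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m)$ be a Noetherian local ring of dimension $d$, and let $\lambda$ denote length. A basic measure of the singularity of $R$ is its Hilbert function $H_R(j)=\lambda(\m^j/\m^{j+1})$. It is carried by the first of the two graded rings
\[
\G=\bigoplus_{j\geq0}\m^j/\m^{j+1}
\qquad\text{and}\qquad
\overline{\G}=\bigoplus_{j\geq0}\overline{\m^j}/\overline{\m^{j+1}},
\]
the second being attached to the normal filtration, that is, to the integral closures of the powers of $\m$. If $\G$ has positive depth then $H_R$ is non-decreasing. If $\G$ is a complete intersection then $H_R$ is determined by $d$ and the degrees of the equations. However, good properties of $R$ seldom pass to $\G$, and it is an old problem to decide what they do imply about $H_R$. A survey is given in \cite{R}.

\medskip

Much of the work on this problem concerns monotonicity in dimension one. Elias \cite{E} proved Sally's conjecture that $H_R$ is non-decreasing when $R$ is equicharacteristic and Cohen-Macaulay of embedding dimension three. This fails in larger embedding dimension \cite{HW,GR}, where $H_R$ can have any number of valleys (see the introduction of \cite{ERV}). Rossi \cite[Problem 4.9]{R} asked whether the Gorenstein property restores monotonicity, and Oneto, Strazzanti and Tamone \cite{OST} showed that it does not.

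For complete intersections, Puthenpurakal \cite{P1} proved monotonicity in codimension two and any positive dimension. Monotonicity in dimension one and arbitrary codimension is recorded as a long-standing conjecture in \cite{P2}. Some families of small codimension are described in detail in \cite{ERV,JMR}. Higher dimension is harder to reach by examples, because adjoining a variable to $R$ replaces $H_R$ by its sequence of partial sums, which never decreases.

\medskip

The normal filtration is better behaved, and it sometimes controls the $\m$-adic one. Suppose that $R$ is analytically unramified and Cohen-Macaulay, with $d\geq3$, infinite residue field and type at most two. Extending a theorem of Itoh \cite{I}, Corso, Polini and Rossi \cite[Theorem 3.6]{CPR} proved that if the third normal Hilbert coefficient of $\m$ vanishes, then $\overline{\G}$ is Cohen-Macaulay and $\G$ has depth at least $d-1$. In the Gorenstein case $\G$ is Cohen-Macaulay too. One may ask how much of this control is due to the structure of $R$ and of $\overline{\G}$, and would survive without the numerical hypothesis.

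\medskip

Our answer is that the shape of $H_R$ remains completely free, in every dimension, even when both $R$ and $\overline{\G}$ are complete intersections. Let $f\colon[0,1]\to(0,\infty)$ be continuous and let $\varepsilon>0$. Given positive integers $j_0$ and $L$, we say that $H_R$ \emph{follows $f$ within $\varepsilon$ on $[j_0,j_0+L]$} if there is a real number $c>0$ such that
\begin{equation}\label{follow}
\left|\frac{H_R(j_0+i)}{c}-f\Big(\frac iL\Big)\right|\leq\varepsilon
\qquad\text{for all integers }0\leq i\leq L.
\end{equation}

The paper is organized as follows. In Section 2 we prove that every Noetherian local ring of positive dimension has a finite free local extension, with complete intersection closed fiber, whose Hilbert function follows $f$ within $\varepsilon$ (Theorem~\ref{shape}). Thus every shape occurs for complete intersections of any positive dimension and any characteristic, and also for Cohen-Macaulay rings of any given type.

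The extension is obtained by adjoining roots of monomials. This is a classical way to build complete intersections, going back to the gluing of semigroups \cite{D}. Its effect on Hilbert functions was studied in \cite{AMS}, and reading the order of an element from its longest factorization is standard in that setting. What we add is a system of roots in which many independent blocks of variables draw on the same generators of the maximal ideal (Proposition~\ref{order}). The law of large numbers then lets us prescribe the Hilbert-Samuel function (Proposition~\ref{samuel}).

In Section 3 we change the equations in high order. Over any infinite field we obtain a complete intersection $R$ of dimension $d$, with an isolated singularity, such that $\overline{\G}$ is a reduced complete intersection and $H_R$ follows $f$ within $\varepsilon$ (Theorem~\ref{main}). So monotonicity fails for normal complete intersections of every dimension $d\geq2$ and for factorial ones of every dimension $d\geq4$. In fact $H_R$ can fall by an arbitrarily large factor, arbitrarily many times (Corollary~\ref{values}). The embedding dimension of our rings is very large and depends on $f$ and $\varepsilon$; we make no claim about bounded codimension.

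\section{Root extensions and their Hilbert functions}

Throughout this section $(P,\n)$ is a Noetherian local ring of dimension $d>0$, and $w_1,\ldots,w_v$ generate $\n$. Monomials are treated as formal words, so degree and divisibility always refer to exponents. We write $|\beta|$ for the sum of the entries of a vector $\beta$, and $t_+=\max\{t,0\}$. We first describe a class of extensions of $P$ in which the powers of the maximal ideal can be written down.

\begin{discussion}\label{root}
Let $y_1,\ldots,y_m,x_1,\ldots,x_l$ be indeterminates, and let $Q_1,\ldots,Q_m$ and $r_1,\ldots,r_l$ be integers greater than one. Let $a_1,\ldots,a_l$ be monomials in $w$ and $y$, each involving at least one of the $y$'s. We call
\[
T=P[y,x]/(y_1^{Q_1},\ldots,y_m^{Q_m},\ x_1^{r_1}-a_1,\ldots,x_l^{r_l}-a_l)
\]
a \emph{root extension} of $P$. It is a free $P$-module with basis
\[
\U=\{\,y^\beta x^\kappa \;:\; 0\leq\beta_i<Q_i,\ 0\leq\kappa_i<r_i\,\}.
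\]
The ring $T$ is local, with maximal ideal $\m=(w,y,x)$ and the same residue field as $P$, and $T/\n T$ is an Artinian complete intersection. Hence $T$ has dimension $d$. If $P$ is Cohen-Macaulay then $T$ is Cohen-Macaulay of the same type, and if $P$ is a complete intersection then so is $T$.

Call $r_i-\deg a_i$ the \emph{gain} of $a_i$, and let the gain of a product $a^\gamma=\prod a_i^{\gamma_i}$ be the sum of the gains of its factors. For $u=y^\beta x^\kappa\in\U$ and $\nu\in{\mathbb N}^v$ set
\begin{equation}\label{omega}
\omega_u(\nu)=|\nu|+|\beta|+|\kappa|+\max\{\text{gain of }a^\gamma \;:\; a^\gamma\text{ divides }w^\nu y^\beta\}.
\end{equation}
As a $P$-module, $\m^j$ is generated by the monomials in $w,y,x$ of degree at least $j$. In such a monomial, replace each $x_i^{r_i}$ by $a_i$ as often as possible. The result is either divisible by some $y_i^{Q_i}$, hence zero in $T$, or of the form $w^\nu u$ with $u\in\U$. The monomials that lead to $w^\nu u$ are exactly
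\[
(w^\nu y^\beta/a^\gamma)\,x^\kappa\textstyle\prod_i x_i^{r_i\gamma_i},
\qquad\text{where $a^\gamma$ divides $w^\nu y^\beta$},
\]
and $\omega_u(\nu)$ is the largest of their degrees. Therefore
\begin{equation}\label{powers}
\m^j=\sum_{\omega_u(\nu)\geq j}P\,w^\nu u .
\end{equation}
\end{discussion}

Next we specify the roots to be adjoined.

\begin{discussion}\label{blocks}
Fix a finite set $\B$, integers $K,h,p\geq2$, and an integer $Q_b\geq2$ for each $b\in\B$. The $y$'s are divided into \emph{blocks} $y_b=(y_{b,1},\ldots,y_{b,K})$, one for each $b\in\B$, and satisfy $y_{b,i}^{Q_b}=0$. We write $\beta=(\beta_b)_{b\in\B}$ accordingly. We adjoin an $r$-th root of $a$ for each of the following pairs $(a,r)$.
\begin{itemize}
\item[(I)] For each generator $w_t$, each nonempty subset $B\subseteq\B$, and each choice of one variable $y_{b,i_b}$ from every block in $B$:
\[
a=w_t\textstyle\prod_{b\in B}y_{b,i_b},\qquad r=1+p|B|.
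\]
\item[(II)] For each $b\in\B$ and each $\alpha\in{\mathbb N}^K$ with $|\alpha|\geq2$ and $h\alpha_i<Q_b$ for all $i$:
\[
a=y_b^{h\alpha},\qquad r=ph(|\alpha|-1).
\]
\end{itemize}
A monomial of degree $\mu$ in the $y$'s has gain $(p-1)\mu$ in case (I), and gain $(p-1)\mu-ph$ in case (II). We also require that $p$ be divisible by all the numbers $|\alpha|-1$ in (II). This will be used only in Section 3.
\end{discussion}

For these roots the maximum in (\ref{omega}) can be computed one block at a time.

\begin{proposition}\label{order}
Let $T$ be as in Discussion~\ref{blocks} and let $u=y^\beta x^\kappa\in\U$.
\begin{itemize}
\item[$(a)$] The number $\omega_u(\nu)$ depends only on $u$ and $n=|\nu|$. Written as $\omega_u(n)$, it is strictly increasing in $n$.
\item[$(b)$] If $n_u(j)$ is the least $n\geq0$ with $\omega_u(n)\geq j$, then
\[
\lambda(T/\m^j)=\sum_{u\in\U}\lambda(P/\n^{n_u(j)}).
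\]
\item[$(c)$] For $n\geq(K+1)h$ one has
\[
\omega_u(n)=n+|\kappa|+p|\beta|-ph\sum_{b\in\B}\ell_b(n),
\]
where $\ell_b(n)=\min\{\,(p-1)(|\beta_b|-n)_+/ph,\ 1\,\}$.
\end{itemize}
\end{proposition}
\begin{proof}
If $a^\gamma$ divides $w^\nu y^\beta$, then its $y$-part divides $y^\beta$ and it has at most $n$ factors of type (I). Conversely, suppose that $a^\gamma$ has these two properties. We can then change the $w_t$'s in its factors of type (I), without changing the gain, so that it divides $w^\nu y^\beta$. Thus the maximum in (\ref{omega}) depends on $\nu$ only through $n$ and does not decrease with $n$. This proves $(a)$. Now (\ref{powers}) reads $\m^j=\bigoplus_u\n^{n_u(j)}u$, which gives $(b)$.

For $(c)$, let $a^\gamma$ divide $w^\nu y^\beta$. Suppose that it has degree $\mu_b$ in the block $y_b$ and has $t_b$ factors of type (II) from that block. Its gain is $\sum_b\big((p-1)\mu_b-ph\,t_b\big)$. We always have $\mu_b\leq|\beta_b|$. If $t_b=0$ we also have $\mu_b\leq n$, since a factor of type (I) contains at most one variable of $y_b$. So the block $y_b$ contributes at most
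\[
\max\big\{(p-1)\min\{n,|\beta_b|\},\ (p-1)|\beta_b|-ph\big\}=(p-1)|\beta_b|-ph\,\ell_b(n).
\]

It remains to attain all these bounds at once. For each $b$ with $\ell_b(n)=1$, take the factor of type (II) with $\alpha_i=\lfloor\beta_{b,i}/h\rfloor$. This is allowed, because $|\beta_b|>n\geq(K+1)h$ forces $|\alpha|\geq2$. It leaves degree less than $Kh\leq n$ in that block. From the other blocks take no factor of type (II). Let $\rho_b$ be the degree of what is left of $y_b^{\beta_b}$. For $i=1,\ldots,n$, take a factor of type (I) containing one of the remaining variables from each block with $\rho_b\geq i$, as long as there is such a block. These factors use $\min\{n,\rho_b\}$ variables of $y_b$, so every block attains its bound.
\end{proof}

\begin{remark}
By $(c)$, the block $y_b$ causes a jump of $ph$ in $\omega_u(n)$ as $n$ approaches $|\beta_b|$. A single $w_t$ serves all the blocks at once, so these thresholds do not add up: each block jumps at its own value of $n$. For large $K$ and most $u$, the number $|\beta_b|$ is close to $KQ_b/2$. Thus the numbers $Q_b$ decide where $\omega_u$ grows.
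\end{remark}

To make this precise we choose $u\in\U$ uniformly at random. We use Chebyshev's inequality and the following inequality of Hoeffding \cite[Theorem 2]{H}. If $Y$ is a sum of independent random variables taking values in intervals of lengths $c_1,\ldots,c_n$, then
\begin{equation}\label{hoeffding}
\Pr(|Y-\E Y|\geq\xi)\leq2\exp\big(-2\xi^2/\textstyle\sum c_i^2\big)\qquad\text{for all }\xi>0.
\end{equation}

\begin{proposition}\label{samuel}
Let $f\colon[-1,2]\to(0,\infty)$ be continuous and let $\delta>0$. There are a ring $T$ as in Discussion~\ref{blocks}, integers $j_0\geq L\geq1/\delta$, and a real number $c>0$ such that
\[
\left|\frac{\lambda(T/\m^j)}{c}-1-\int_{-1}^{s}f\,\right|\leq\delta
\]
for every integer $j$ with $s=(j-j_0)/L\in[-\frac12,\frac32]$.
\end{proposition}
\begin{proof}
Put $\tau(t)=(1+\int_{-1}^tf)^{1/d}$ and $q=\lceil4\tau(2)\rceil$. The function $\tau$ is continuous and strictly increasing on $[-1,2]$, with $1\leq\tau\leq q/4$. Given integers $K,N,h\geq2$, we apply Discussion~\ref{blocks} with
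\[
\B=\{b\in{\mathbb Z}: -N<b\leq2N\},\qquad Q_b=\lceil4h\,\tau(b/N)\rceil,\qquad p=(Kq)!\,.
\]
Since $4h\leq Q_b\leq qh$, each $\alpha$ in (II) has entries less than $q$. Hence $|\alpha|-1$ divides $p$, as required.

Choose $u=y^\beta x^\kappa$ uniformly in $\U$. The entries of $\beta$ and $\kappa$ are then independent and uniformly distributed. Set
\[
Y=|\kappa|+p|\beta|,\qquad L=Nph,\qquad j_0=\lfloor\E Y\rfloor-2L,\qquad M=2Kh.
\]
We have $\E Y\geq3NKp(4h-1)/2\geq3L$, so $j_0\geq L$.

We let first $h$, then $N$, and finally $K$ tend to infinity. Thus a quantity $\xi$ \emph{tends to zero} if
\[
\lim_{K\to\infty}\ \limsup_{N\to\infty}\ \limsup_{h\to\infty}\ \sup|\xi|=0,
\]
where the supremum is over those of the parameters $b\in\B$, $t\in[-1,2]$ and $s\in[-\frac12,\frac32]$ on which $\xi$ depends. Convergence in probability and in $d$-th mean are understood in the same way.

\smallskip
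\emph{Step 1: $(Y-\E Y)/L$ tends to zero in probability.} The independent summands of $Y$ are of three kinds:
\begin{itemize}
\item $3NK$ summands $p\beta_{b,i}$, with values in $[0,pqh]$;
\item at most $3Nq^K$ entries of $\kappa$ of type (II), with values in $[0,pKqh]$;
\item at most $v(K+1)^{3N}$ entries of $\kappa$ of type (I), with values in $[0,3pN]$.
\end{itemize}
Let $C=3p^2q^2(K+K^2q^K)$, which does not depend on $N$ or $h$. The first two kinds contribute at most $CNh^2$ to the sum of squares in (\ref{hoeffding}). The bound for the third kind does not depend on $h$, so it too is at most $CNh^2$ when $h$ is large. For such $h$,
\begin{equation}\label{tail}
\Pr(|Y-\E Y|\geq\xi)\leq2\exp\big(-\xi^2/(CNh^2)\big).
\end{equation}
For $\xi=\eta L$ with $\eta>0$ fixed, this is at most $2\exp(-\eta^2N/C)$, which tends to zero.

\smallskip
\emph{Step 2: if $M_t=\lceil M\tau(t)\rceil$, then $(\omega_u(M_t)-j_0)/L-t$ tends to zero in probability.} Since $M_t\geq(K+1)h$, Proposition~\ref{order}$(c)$ gives
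\begin{equation}\label{scaled}
\frac{\omega_u(M_t)-j_0}{L}=\frac{M_t}{L}+\frac{Y-\lfloor\E Y\rfloor}{L}+2-\frac1N\sum_{b\in\B}\ell_b(M_t).
\end{equation}
The first term on the right is at most $Kq/N$, and the second is handled by Step 1. So it suffices to show that the last sum, divided by $N$, approaches $2-t$.

The mean of $|\beta_b|/M$ differs from $\tau(b/N)$ by at most $1/(4h)$, and its variance is at most $q^2/K$. By Chebyshev's inequality, $|\beta_b|/M-\tau(b/N)$ tends to zero in probability. Moreover,
\[
\ell_b(M_t)=0\ \text{ if }\ |\beta_b|\leq M_t,
\qquad
\ell_b(M_t)=1\ \text{ if }\ |\beta_b|\geq M_t+2h,
\]
and $2h/M=1/K$. Fix $\zeta>0$. There is $\zeta'>0$ such that $\tau(t')-\tau(t)\geq\zeta'$ whenever $t'-t\geq\zeta$. Hence for each $b$ with $b/N\leq t-\zeta$ we have $\ell_b(M_t)=0$ with probability tending to one. Likewise, for each $b$ with $b/N\geq t+\zeta$ we have $\ell_b(M_t)=1$ with probability tending to one. At most $2\zeta N+1$ blocks remain, and $0\leq\ell_b\leq1$. Finally, the number of $b$ with $b/N>t$ differs from $N(2-t)$ by at most one. Therefore
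\[
\E\,\Big|\frac1N\sum_{b\in\B}\ell_b(M_t)-(2-t)\Big|\leq2\zeta+\frac2N+\xi,
\]
where $\xi$ tends to zero. As $\zeta$ is arbitrary, the left side tends to zero, and the claim follows from (\ref{scaled}).

\smallskip
\emph{Step 3: if $s=(j-j_0)/L\in[-\frac12,\frac32]$, then $n_u(j)/M-\tau(s)$ tends to zero in $d$-th mean.} Fix $0<\eta\leq\frac12$. By Step 2, with probability tending to one we have
\[
\omega_u(M_{s-\eta})<j<\omega_u(M_{s+\eta}).
\]
Since $\omega_u$ is increasing, this implies $M_{s-\eta}<n_u(j)\leq M_{s+\eta}$. By the uniform continuity of $\tau$, we conclude that $n_u(j)/M-\tau(s)$ tends to zero in probability. As $\tau(s)\leq q/4$, the bounded variable $\min\{n_u(j)/M,\,q/2\}-\tau(s)$ then tends to zero in $d$-th mean.

We still have to control large values of $n_u(j)$. For $n\geq Kqh=Mq/2$ all the $\ell_b(n)$ vanish, so $\omega_u(n)=n+Y$. Hence $n_u(j)\leq\max\{Mq/2,\,j-Y\}$. Since $j\leq\E Y-L/2$, we get
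\[
\big(n_u(j)/M-q/2\big)_+\leq W,\qquad\text{where } W=(\E Y-Y-L/2)_+/M.
\]
Using $L\geq Nh$ and $M\geq h$ in (\ref{tail}), we find for $\xi\geq0$
\[
\Pr(W>\xi)\leq2\exp\Big(-\frac{(N/2+\xi)^2}{CN}\Big)\leq2\exp\Big(-\frac{N/4+\xi}{C}\Big).
\]
Thus $\E W^d\leq2\,d!\,C^d\exp(-N/4C)$, which tends to zero. This completes Step 3.

\smallskip
Let $e_0$ be the multiplicity of $P$, and put $c=|\U|\,e_0M^d/d!$. We have $\lambda(P/\n^n)=e_0n^d/d!+O(1+n^{d-1})$, with a constant depending only on $P$. By Proposition~\ref{order}$(b)$,
\[
\frac{\lambda(T/\m^j)}{c}=\E\Big(\frac{n_u(j)}{M}\Big)^{d}+O\Big(\frac1M\Big(1+\E\Big(\frac{n_u(j)}{M}\Big)^{d-1}\Big)\Big).
\]
By Step 3, the difference between this number and $\tau(s)^d=1+\int_{-1}^sf$ tends to zero. So it suffices to choose $K$, then $N$, and then $h$ large enough.
\end{proof}

One more nilpotent variable converts this estimate for the Hilbert-Samuel function into an estimate for each value of the Hilbert function.

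\begin{theorem}\label{shape}
Let $P$ be a Noetherian local ring of positive dimension. Let $f\colon[0,1]\to(0,\infty)$ be continuous and let $\varepsilon>0$. Then $P$ has a root extension $T'$ whose Hilbert function follows $f$ within $\varepsilon$ on some interval $[j_0,j_0+L]$, where $L$ can be taken arbitrarily large. In particular, $T'$ is a finite free local $P$-algebra with complete intersection closed fiber.
\end{theorem}
\begin{proof}
Extend $f$ to a positive continuous function on $[-1,2]$. Choose $0<\eta\leq\frac14$ such that $|f(s)-f(s')|\leq\varepsilon/2$ whenever $|s-s'|\leq2\eta$. Apply Proposition~\ref{samuel} with any $\delta\leq\min\{\varepsilon\eta/4,\,\eta/2\}$, and set $r=\lceil\eta L\rceil$. Since $L\geq2/\eta$, we have $r\geq2$ and $\eta\leq r/L\leq2\eta$.

The ring $T'=T[z]/(z^r)$ is again a root extension of $P$, with $z$ as an additional $y$-variable. The $j$-th power of its maximal ideal is $\bigoplus_{i<r}\m^{j-i}z^i$, where $\m^n=T$ for $n\leq 0$. Hence
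\begin{equation}\label{window}
H_{T'}(j)=\lambda(T/\m^{j+1})-\lambda(T/\m^{j+1-r}).
\end{equation}
Let $0\leq i\leq L$. The interval $[s_0,s_1]=[(i+1-r)/L,\,(i+1)/L]$ lies in $[-\frac12,\frac32]$, contains $i/L$, and has length $r/L$. By (\ref{window}) and Proposition~\ref{samuel},
\[
\left|\frac{H_{T'}(j_0+i)}{c}-\int_{s_0}^{s_1}f\,\right|\leq2\delta .
\]
Dividing by $r/L$, we obtain
\[
\left|\frac{H_{T'}(j_0+i)}{cr/L}-f\Big(\frac iL\Big)\right|\leq\frac{2\delta}{\eta}+\frac\varepsilon2\leq\varepsilon .
\]
This is (\ref{follow}). Since $L\geq1/\delta$, we can make $L$ as large as we wish.
\end{proof}

\section{Isolated singularities and the normal filtration}

The rings of Section 2 are not reduced. We now show that this plays no role, because finitely many values of the Hilbert function depend only on the terms of low order in the equations. From here on $k$ is an infinite field and $P=k[\![w_1,\ldots,w_d]\!]$ with $d>0$.

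\begin{discussion}\label{weights}
Let $T$ be a root extension of $P$. Give each $w_t$ weight $1$ and each $y_i$ weight $D$. We call $T$ \emph{gradable} if there are arbitrarily large integers $D$ such that $r_i$ divides $\wt(a_i)$ for every $i$.

The rings of Discussion~\ref{blocks} are gradable. Indeed, $p$ is prime to $\Pi=\prod_{n=1}^{|\B|}(1+pn)$, so there are arbitrarily large $D$ with
\[
D\equiv0\pmod{p^2}\qquad\text{and}\qquad D\equiv p\pmod{\Pi}.
\]
In case (I) we have $\wt(a)=1+D|B|\equiv0$ modulo $1+p|B|$. In case (II) we have $\wt(a)=Dh|\alpha|$, which is divisible by $ph(|\alpha|-1)$ because $|\alpha|-1$ divides $p$.

Adjoining a $y$-variable that occurs in no $a_i$ preserves gradability. Hence the ring $T'$ constructed in Theorem~\ref{shape} is gradable.
\end{discussion}

\begin{proposition}\label{perturb}
Let $T$ be a gradable root extension of $P$, and let $J$ be a positive integer. There is a complete local $k$-algebra $(R,\m)$ with residue field $k$ such that:
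\begin{itemize}
\item[$(a)$] $H_R(j)=H_T(j)$ for all $j\leq J$;
\item[$(b)$] $R$ is a complete intersection of dimension $d$ with an isolated singularity;
\item[$(c)$] the associated graded ring $\overline{\G}$ of the normal filtration of $\m$ is a reduced complete intersection.
\end{itemize}
\end{proposition}
\begin{proof}
Choose $D$ as in Discussion~\ref{weights}, so large that $D>J$ and $D>Jr_i$ for all $i$. Give $x_i$ the integer weight $\wt(a_i)/r_i$. Then all the $y$'s and $x$'s have weight greater than $J$. For an integer $n$, let $\sigma(n)=1$ if $n=0$ in $k$, and $\sigma(n)=0$ otherwise. Consider the weighted homogeneous polynomials
\[
y_i^{Q_i}-\sigma(Q_i)\,w_1^{D(Q_i-1)}y_i-w_1^{DQ_i},
\qquad
x_i^{r_i}-\sigma(r_i)\,w_1^{\wt(x_i)(r_i-1)}x_i-a_i,
\]
and call them $F_1,\ldots,F_n$. They involve $n+d$ variables, which we also denote by $X_1,\ldots,X_{n+d}$. They differ from the equations of $T$ only by terms of degree greater than $J$.

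The graded ring $A=k[X]/(F_1,\ldots,F_n)$ is a finite free $k[w]$-module, so the $F_i$ form a regular sequence. We claim that $A$ is reduced. Over any extension field of $k$, a polynomial $Z^r-\sigma(r)c_1Z-c_0$ with $r\geq2$ and $c_0c_1\neq0$ has simple nonzero roots. So adjoining the $y$'s to $k(w)$ gives an \'etale algebra in which the $y$'s, and hence the $a_i$, are units. Adjoining the $x$'s then gives an \'etale algebra again. This algebra is $A\otimes_{k[w]}k(w)$, and it contains $A$. The claim follows.

Fix an integer $\mu$ larger than $J$ and than the weights of the $F_i$. Let $V$ be the space of $n$-tuples $g=(g_1,\ldots,g_n)$ of linear combinations of monomials of degrees $\mu$ and $\mu+1$. For $g\in V$ put
\[
R=k[\![X]\!]/(f_1,\ldots,f_n),\qquad f_i=F_i+g_i.
\]
The $f_i$ agree with the equations of $T$ modulo $(X)^{J+1}$, so $(a)$ holds.

\smallskip
We next prove $(c)$, for any $g$. Filter $k[\![X]\!]$ by weight, and let $R_j$ be the image in $R$ of the ideal of series of weight at least $j$. The initial form of $f_i$ is $F_i$, and the $F_i$ generate the initial ideal of $(f_1,\ldots,f_n)$. To see this, let $0\neq\varphi=\sum c_if_i$, and suppose that the least weight of the products $c_if_i$ is smaller than the weight of $\varphi$. The terms of that least weight give a relation among the $F_i$, which is a combination of Koszul relations. Subtracting the same combination of Koszul relations among the $f_i$ raises the least weight. After finitely many steps it equals the weight of $\varphi$, and then the initial form of $\varphi$ lies in $(F_1,\ldots,F_n)$. Therefore
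\[
\textstyle\bigoplus_{j\geq0}R_j/R_{j+1}\cong A .
\]

We show that $R_j=\overline{\m^j}$. All weights are at least one, so $\m^j\subseteq R_j$. The ring $A$ is finite over $k[w]$ and the $w_t$ have weight one. Hence $R_{j+1}=(w)R_j+R_{j+2}$ for $j\gg0$. Iterating and using Krull's intersection theorem, we get
\begin{equation}\label{stable}
R_{j+1}=(w)R_j\qquad\text{for }j\gg0.
\end{equation}
Thus $\bigoplus_jR_j$ is a finite module over the Rees algebra of $\m$, and so $R_j\subseteq\overline{\m^j}$.

Conversely, let $0\neq\varphi\in\overline{\m^j}$, say $\varphi\in R_i\setminus R_{i+1}$. As $A$ is reduced, $\varphi^t\notin R_{it+1}$ for all $t\geq1$. If $i<j$, an equation of integral dependence of degree $t$ over $\m^j$ would put $\varphi^t$ in $R_{it+1}$. Hence $i\geq j$. This proves that $\overline{\G}\cong A$, and $(c)$ follows.

\smallskip
By (\ref{stable}) the ideal $(w)R$ is $\m$-primary, so $\dim R\leq d$. Since $R$ is defined by $n$ equations in $n+d$ variables, it is a complete intersection of dimension $d$.

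It remains to choose $g$. Let $\xi\neq0$ be a point of $\bar k^{\,n+d}$, say with $\xi_1\neq0$. The polynomials $X_1^\mu$ and $X_1^\mu(X_i-\xi_i)$, for $1\leq i\leq n+d$, span the space of first-order jets at $\xi$. So, as $g$ varies in $V\otimes_k\bar k$, the values and the Jacobian matrix of $f_1,\ldots,f_n$ at $\xi$ are arbitrary. The condition that all the values vanish and the matrix has rank less than $n$ therefore has codimension $n+(d+1)$.

The point $\xi$ varies in a space of dimension only $n+d$. Hence the tuples $g$ that satisfy this condition at some $\xi\neq0$ lie in a proper closed subset of $V\otimes_k\bar k$. Since $k$ is infinite, we can choose $g\in V$ outside that subset. The maximal minors of the Jacobian matrix then generate an ideal of $R$ that contains a power of $\m$. Thus $R$ has an isolated singularity, and $(b)$ holds.
\end{proof}

We can now prove our main result.

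\begin{theorem}\label{main}
Let $k$ be an infinite field and let $d>0$. Let $f\colon[0,1]\to(0,\infty)$ be continuous and let $\varepsilon>0$. There is a complete local $k$-algebra $(R,\m)$ with residue field $k$ such that:
\begin{itemize}
\item[$(a)$] $H_R$ follows $f$ within $\varepsilon$ on some interval $[j_0,j_0+L]$, where $L$ can be taken arbitrarily large;
\item[$(b)$] $R$ is a complete intersection of dimension $d$ with an isolated singularity; in particular it is reduced, it is a normal domain if $d\geq2$, and it is factorial if $d\geq4$;
\item[$(c)$] $\overline{\G}$ is a reduced complete intersection.
\end{itemize}
\end{theorem}
\begin{proof}
Let $T'$ be the ring constructed in Theorem~\ref{shape} for $P=k[\![w_1,\ldots,w_d]\!]$. It is gradable by Discussion~\ref{weights}, so we may apply Proposition~\ref{perturb} with $J=j_0+L$. Reducedness and normality follow from Serre's criteria. Factoriality follows from Grothendieck's theorem that a local complete intersection which is factorial in codimension at most three is factorial \cite[XI, Corollaire 3.14]{SGA}.
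\end{proof}

In particular, any finite list of ratios is approximated by values of such a Hilbert function.

\begin{corollary}\label{values}
Let $d>0$, let $c_1,\ldots,c_n$ be positive real numbers, and let $\varepsilon>0$. There are a ring $R$ satisfying $(b)$ and $(c)$ of Theorem~\ref{main} and integers $j_1<\cdots<j_n$ such that
\[
\left|\frac{H_R(j_i)}{H_R(j_1)}-\frac{c_i}{c_1}\right|<\varepsilon\qquad\text{for }1\leq i\leq n.
\]
Thus $H_R$ can fall by an arbitrarily large factor, arbitrarily many times. Whenever it falls, $\G$ has depth zero, although $\overline{\G}$ is Cohen-Macaulay.
\end{corollary}
\begin{proof}
Choose a positive continuous $f$ that is equal to $c_1,\ldots,c_n$ on $n$ disjoint subintervals of $[0,1]$ of positive length, in this order. Apply Theorem~\ref{main} with a sufficiently small tolerance, and with $L$ so large that each subinterval contains a point $i/L$. For the last assertion, note that if $\G$ had positive depth it would have a regular element of degree one, and $H_R$ would be non-decreasing.
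\end{proof}

\begin{remark}
Every shape also occurs in dimension zero. With $T'$ as in the proof of Theorem~\ref{main} and $J=j_0+L$, the ring $T'/(w_1^{J+1},\ldots,w_d^{J+1})$ is an Artinian complete intersection with the same Hilbert function as $T'$ in degrees at most $J$. By contrast, a standard graded Artinian complete intersection always has a symmetric and unimodal Hilbert function.
\end{remark}

\begin{remark}
In our construction $j_0$ is much larger than $L$. We do not know whether every shape can be obtained with $j_0/L$ bounded. Nor do we know, for a given $d\geq2$, the least codimension of a $d$-dimensional complete intersection whose Hilbert function decreases somewhere. By \cite{P1} it is at least three.
\end{remark}

The inequality (\ref{follow}) does not compare consecutive values of the Hilbert function. Our final example shows that one more variable is enough to do so.

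\begin{example}
Fix $d>0$. Let $T'$ be the ring constructed in Theorem~\ref{shape} for $P=k[\![w_1,\ldots,w_d]\!]$, $f(s)=2-s$ and $\varepsilon=1/10$, with $L\geq4$, and let $c$ be the constant in (\ref{follow}). Put $r=\lceil L/2\rceil$ and $T''=T'[z']/(z'^{\,r})$. As in (\ref{window}), for $j_0+r\leq j\leq j_0+L$ we have
\[
H_{T''}(j)-H_{T''}(j-1)=H_{T'}(j)-H_{T'}(j-r)\leq c\Big(-\frac12+\frac2{10}\Big)<0 .
\]
The ring $T''$ is gradable, so Proposition~\ref{perturb} applies with $J=j_0+L$. It gives an isolated complete intersection singularity $R$ of dimension $d$ whose Hilbert function decreases strictly in at least $L/2$ consecutive degrees, with $L$ as large as we please. The normal Hilbert function of the same ring is non-decreasing, since $\overline{\G}$ is a free module over $k[w_1,\ldots,w_d]$.
\end{example}

\end{document}
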